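# The envelope of holomorphy of the permuted extended tube

Claude

*Autonomous unpublished manuscript*

Zhou ([Z]) and Heinzner ([H]) proved that the extended future tube is a domain of holomorphy. This settles how far Lorentz invariance and positivity of the energy continue the $n$-point functions of a quantum field. We consider the same problem with locality added.

Let $d\ge2$ and $n\ge2$. We use Euclidean coordinates $w=x+iy$ on complex Minkowski space $V=\mathbb C^d$. Thus time is $iw_0$ and the Lorentz square is $-Q(w)$, where $Q(w)=w_0^2+\dots+w_{d-1}^2$. Writing $x=(x_0,x')$ and $y=(y_0,y')$, the future tube is
$$T=\{x+iy;\ x_0>|y'|\}.$$
For $z=(z^1,\dots,z^n)\in V^n$ put $z^{ab}:=z^a-z^b$. The set
$$Y:=\{z\in V^n;\ z^{ab}\in T\cup -T\ \text{ for all } a\ne b\}$$
consists of $n!$ convex tubes, one for each ordering of the points. The *permuted extended tube* is
$$\mathcal U:=G\cdot Y,$$
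where the complex Lorentz group $G=\mathrm{SO}_d(\mathbb C)$ acts diagonally. By locality the Wightman functions of all orderings define one holomorphic function on $\mathcal U$ ([J], [S-W], [T]). Already for $n=3$ this is not a domain of holomorphy. Its envelope of holomorphy is a priori a Riemann domain which may have many sheets.

**Theorem 1.** *The envelope of holomorphy of the permuted extended tube is schlicht. It is a Runge domain $\Omega\subset V^n$, and for $z\in V^n$ the following are equivalent.*

(a) *$z\in\Omega$.*

(b) *$z$ lies in the polynomial hull $\widehat K$ of a compact set $K\subset\mathcal U$.*

(c) *There is a polynomial map $f:\mathbb C\to V^n$ with $f(0)=z$ which sends the unit circle into $\mathcal U$.*

In particular every Wightman function is a limit of polynomials on $\mathcal U$. In §3 we also show that each boundary point of $\Omega$ is a singularity of a tempered, invariant and local $n$-point function with positive energy. So $\Omega$ is exactly the domain of analyticity which these linear axioms guarantee.

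The problem of finding this envelope goes back to Källén and Wightman, who solved it for $n=3$ in 1958 ([K-W]). For general $n$, Ruelle showed that it contains the totally spacelike points ([R]). Kontsevich and Segal showed that it contains all configurations in certain real subspaces of $V$ ([K-S], Proposition 2.3). The successors [H-S] and [Ku] of [Z] and [H] concern a single ordering of the points. To my knowledge neither schlichtness nor polynomial approximation was known for general $n$. Unlike [K-W], Theorem 1 does not give equations for the boundary.

For an arbitrary domain, every point of the envelope lies on an analytic disc with boundary in the domain ([Jö]). However, a given disc with boundary in the domain need not lift to the envelope, and two discs with the same centre may lead to different sheets. We prove that neither happens for a large class of domains of configurations.

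Let $N:=\{w\in V;\ Q(w)\in(-\infty,0]\}$. Let $\mathcal D$ be the space of smooth compactly supported maps $h:\mathbb R^d\to\mathbb R^d$, and let $M_h:=\{x+ih(x);\ x\in\mathbb R^d\}$ be the graph of $h$. By $\mathrm{Conf}(M)$ we denote the set of $n$-tuples of distinct points of $M$. For $z\in \mathrm{Conf}(V)$ and $v\in V^n$ set
$$\|v\|_z:=\max_{a\ne b}\frac{|v^{ab}|}{|z^{ab}|},\qquad B(z,\varepsilon):=\{z+v;\ \|v\|_z<\varepsilon\}.$$
In the convex set $B(z,\varepsilon)$ each difference may move by a fixed fraction of its length.

**Theorem 2.** *Let $X$ be a domain in $V^n$ with the following properties.*

(i) *$z^{ab}\notin N$ for all $z\in X$ and $a\neq b$.*

(ii) *Each point of $X$ lies in $\mathrm{Conf}(M_h)$ for some $h\in\mathcal D$ for which there is an $\varepsilon>0$ with*
$$B(z,\varepsilon)\subset X\quad\text{for all } s\in[0,1] \text{ and all } z\in\mathrm{Conf}(M_{sh}).$$

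*Then the envelope of holomorphy of $X$ is a Runge domain $\Omega\subset V^n$, and* (a), (b), (c) *are equivalent with $X$ in place of $\mathcal U$.*

The proof moves whole graphs rather than $n$ points. In §1 we fill a loop of graphs by a $d$-parameter family of analytic discs. In §2 we use these discs to lift configurations to the envelope. The discs near infinity are constant, and the continuity principle carries their lifts to all the others. In §3 the hypotheses are checked for the permuted tubes.

The idea of placing the points on a curved totally real submanifold is due to Kontsevich and Segal, who use it to formulate a conjecture about the envelope ([K-S]). Our graphs are selected by a different condition, and we make no claim about that conjecture. In the language of [H], the real group here is the diffeomorphism group of $\mathbb R^d$. It has no complexification, and families of discs serve as a substitute, as in Donaldson's work [D]. The continuity method of §1 follows Forstnerič ([F]), and its rescaling step is the usual one for holomorphic curves ([M-S]).

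## 1. Filling loops of totally real graphs

Let $\Delta$ be the unit disc, $S$ its boundary and $\omega_\tau$ the harmonic measure on $S$ of a point $\tau\in\Delta$. A *disc* is a continuous map on $\overline\Delta$ which is holomorphic on $\Delta$. For $0<\varepsilon<1$ set
$$\Gamma_\varepsilon:=\{w\in V;\ \mathrm{dist}(w,N)\ge\varepsilon|w|\}.$$
A vector $w\ne0$ lies in $\Gamma_\varepsilon$ if and only if $w+Aw\notin N$ for all complex linear maps $A$ of norm less than $\varepsilon$. The closed cone $\Gamma_\varepsilon$ meets $N$ only in $0$, and $i\mathbb R^d\subset N$. Hence there is a $c=c(\varepsilon)\in(0,1)$ such that
$$|\mathrm{Re}\,w|\ge\varepsilon|w|,\qquad |Q(w)|\ge c|w|^2,\qquad|\arg Q(w)|\le\pi-c\tag{1}$$
for all $w\in\Gamma_\varepsilon\setminus\{0\}$.

Put $\kappa:=\pi/(2c)$. Define $u:\mathbb C\to[0,\infty)$ by $u(-re^{i\theta}):=r^\kappa\cos\kappa\theta$ for $|\theta|\le c$ and $u:=0$ elsewhere. This function is subharmonic and locally Lipschitz, and $u\circ Q$ vanishes on $\Gamma_\varepsilon$.

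**Lemma 1.** *Let $w\not\equiv0$ be a disc in $V$ with $w(S)\subset\Gamma_\varepsilon$. Then $w(\Delta)\subset\Gamma_\varepsilon\setminus\{0\}$. If $w$ is of class $C^1$ on $\overline\Delta$, then it has no zero on $S$ either.*

*Proof.* Let $\|A\|<\varepsilon$ and $q:=Q(w+Aw)$. On $S$ the function $q$ omits $(-\infty,0)$ and vanishes only where $w$ does. In particular $q\not\equiv0$. The ray $(-\infty,0)$ lies in the unbounded component of $\mathbb C\setminus q(S)$, so $q$ omits it on $\Delta$. By the open mapping theorem $q$ also omits $0$ on $\Delta$. This is the first assertion.

Let $\alpha:=\pi/(2\pi-c)>1/2$. By (1) the harmonic function $\mathrm{Re}\,Q(w)^\alpha$ is positive on $\Delta$. Harnack's inequality bounds it from below by a positive multiple of $1-|\zeta|$. On a radius ending at a zero of $w$ it would be $O((1-|\zeta|)^{2\alpha})$, which is impossible. $\square$

We call $h\in\mathcal D$ *$\varepsilon$-spacelike* if the difference of any two points of $M_h$ lies in $\Gamma_\varepsilon$. Then $h$ has Lipschitz constant at most $1/\varepsilon$, and the tangent spaces of $M_h$ lie in $\Gamma_\varepsilon$. Since every complex line through $0$ meets $N\setminus\{0\}$, the graph is totally real. A family $(h_t)$ in $\mathcal D$ is *smooth* if $h_t(x)$ is smooth in $(t,x)$ and the supports lie in a fixed ball.

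We use two standard facts on boundary value problems.

**Fact 1** ([M-S], Appendix B.4). Let $L\subset\mathbb C^m$ be a closed smooth totally real submanifold of dimension $m$, and let $\Sigma$ be the closed disc or a closed half plane. A $C^1$ map $(\Sigma,\partial\Sigma)\to(\mathbb C^m,L)$ which is holomorphic in the interior is smooth. A sequence of such maps which is bounded in $C^1$ has a subsequence converging with all derivatives on compact subsets of $\Sigma$.

**Fact 2** (see [G]). For $k\ge1$ let $\mathcal A^k$ be the Banach space of discs in $V$ of Hölder class $C^{k,1/2}$. If $A:S\to\mathrm{GL}_d(\mathbb C)$ is of this class, then $w\mapsto\mathrm{Re}(Aw)$ is a Fredholm operator $\mathcal A^k\to C^{k,1/2}(S,\mathbb R^d)$.

**Proposition 1.** *Let $(h_\zeta)_{\zeta\in S}$ be a smooth family of $\varepsilon$-spacelike maps supported in $\{|x|\le R\}$. It extends to a smooth family $(h_\zeta)_{\zeta\in\overline\Delta}$ of such maps for which there is a smooth $\phi:\overline\Delta\times\mathbb R^d\to V$ with the following properties.*

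(i) *$\phi(\cdot,p)$ is a disc for every $p$, and it is the constant $p$ if $|p|\ge R$.*

(ii) *$\phi(\zeta,\cdot)$ is a diffeomorphism onto $M_{h_\zeta}$ for every $\zeta\in\overline\Delta$.*

*Proof.* Call a $C^1$ disc $f$ *attached* if $f(\zeta)\in M_{h_\zeta}$ for all $\zeta\in S$. Its graph has boundary in the totally real manifold
$$L:=\{(\zeta,w);\ \zeta\in S,\ w\in M_{h_\zeta}\}\subset\mathbb C\times V.$$
So attached discs are smooth. By Lemma 1, two attached discs which agree at one point of $\overline\Delta$ are equal. Hence for each $p\in\mathbb R^d$ there is at most one attached disc $f_p$ with $\mathrm{Re}\,f_p(1)=p$. Let $P$ be the set of $p$ for which it exists. If $|p|\ge R$, then $f_p\equiv p$. We show that $P$ is open and closed.

Consider the smooth map
$$\Phi:\mathcal A^k\to C^{k,1/2}(S,\mathbb R^d)\times\mathbb R^d,\qquad \Phi(f)=\bigl(\mathrm{Im}\,f-h_\zeta(\mathrm{Re}\,f),\ \mathrm{Re}\,f(1)\bigr).$$
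Its derivative at any $f\in\mathcal A^k$ is
$$w\mapsto\bigl(\mathrm{Im}\,w-Dh_\zeta(\mathrm{Re}\,f)\,\mathrm{Re}\,w,\ \mathrm{Re}\,w(1)\bigr).$$
The matrices $i+Dh_\zeta$ are invertible because the graphs are totally real. So the derivative is Fredholm, and its index does not depend on $f$. At a constant $f\equiv p$ with $|p|>R$ it is the isomorphism $w\mapsto(\mathrm{Im}\,w,\mathrm{Re}\,w(1))$. Thus the index is zero.

An element $w$ of the kernel is tangent to $M_{h_\zeta}$ for $\zeta\in S$ and satisfies $w(1)=0$. By Lemma 1 it vanishes. Hence $\Phi$ is a local diffeomorphism. It follows that $P$ is open and, since $k$ is arbitrary, that $f_p(\zeta)$ is smooth in $(\zeta,p)$.

If $|p|<R$, then $f_p$ differs everywhere from the constant discs found above. Therefore $|\mathrm{Re}\,f_p|<R$ and $|\mathrm{Im}\,f_p|\le R/\varepsilon$ on $S$. This gives
$$|f_p|\le R+R/\varepsilon\qquad\text{for } p\in P,\ |p|\le R.\tag{2}$$
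By Fact 1, the closedness of $P$ now reduces to the following.

*Claim.* The derivatives of the attached discs are uniformly bounded.

Otherwise there are attached discs $f_j$ and points $\zeta_j\to\zeta_0$ of $S$ with $\lambda_j:=\max|f_j'|=|f_j'(\zeta_j)|\to\infty$. On the closed upper half plane consider
$$t\mapsto\bigl(\zeta_je^{it/\lambda_j},\ f_j(\zeta_je^{it/\lambda_j})\bigr).$$
These maps send $\mathbb R$ to $L$ and are bounded in $C^1$. By Fact 1 a subsequence converges to $(\zeta_0,g)$, where $g$ is bounded, smooth up to the boundary and holomorphic, with $g(\mathbb R)\subset M_{h_{\zeta_0}}$ and $|g'(0)|=1$.

Put $q:=Q(g-g(0))$. The bounded subharmonic function $u\circ q\ge 0$ vanishes on $\mathbb R$, hence everywhere. On the other hand $g'(0)$ is tangent to $M_{h_{\zeta_0}}$, so
$$q(t)=Q(g'(0))\,t^2+O(|t|^3)\quad\text{with}\quad Q(g'(0))\ne0.$$
On a small half circle about $0$ the function $q$ therefore takes values with argument close to $\pi$. There $u\circ q>0$. This contradiction proves the claim.

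Thus $P=\mathbb R^d$, and we set $\phi(\zeta,p):=f_p(\zeta)$. Lemma 1 applies to $f_p-f_{\tilde p}$ for $p\neq\tilde p$, and to the derivative of $f_p$ with respect to $p$ in any nonzero direction. All these discs map $\overline\Delta$ into $\Gamma_\varepsilon\setminus\{0\}$. By (1), $\mathrm{Re}\,\phi(\zeta,\cdot)$ is an injective local diffeomorphism of $\mathbb R^d$. It is the identity on $\{|p|\ge R\}$, so it is a diffeomorphism. Hence $\phi(\zeta,\mathbb R^d)$ is the graph of an $\varepsilon$-spacelike map $h_\zeta$ as required. $\square$

We call $(h_\zeta)_{\zeta\in\overline\Delta}$ the *filling* of the loop. For $w\in V$ let
$$D_\zeta(w):=|\mathrm{Im}\,w-h_\zeta(\mathrm{Re}\,w)|$$
be the vertical distance from $w$ to $M_{h_\zeta}$. The next estimate does not depend on how fast the loop is traversed.

**Lemma 2.** *There is a constant $C=C(\varepsilon,R)$ such that every disc $g$ in $V$ with $|g|\le R$ satisfies*
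$$D_\tau(g(\tau))^{2\kappa}\le C\int_S D_\zeta(g(\zeta))\,d\omega_\tau(\zeta)\qquad\text{for all }\tau\in\Delta.$$

*Proof.* Choose $p$ with $\mathrm{Re}\,\phi(\tau,p)=\mathrm{Re}\,g(\tau)$. Then $|p|\le R$, and by (2) the disc $w:=g-\phi(\cdot,p)$ is bounded in terms of $\varepsilon$ and $R$. For $\zeta\in S$ the vector $w(\zeta)$ is at distance $D_\zeta(g(\zeta))$ from a difference of two points of $M_{h_\zeta}$. Since $u\circ Q$ is locally Lipschitz and vanishes on $\Gamma_\varepsilon$, we get $u(Q(w(\zeta)))\le C\,D_\zeta(g(\zeta))$ on $S$.

The vector $w(\tau)$ is purely imaginary of length $D_\tau(g(\tau))$. Thus $u(Q(w(\tau)))=D_\tau(g(\tau))^{2\kappa}$, and the assertion follows because $u\circ Q\circ w$ is subharmonic. $\square$

## 2. Graphs in the envelope of holomorphy

Let $X$ be as in Theorem 2 and let $\pi:E\to V^n$ be its envelope of holomorphy. This is a Stein Riemann domain which contains $X$. A holomorphic function takes no new values on $E$, so condition (i) holds on $\pi(E)$.

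For $e\in E$ and $v\in V^n$ let $\delta(e,v)\in(0,\infty]$ be the largest $r$ such that $\lambda\mapsto\pi(e)+\lambda v$, $|\lambda|<r$, lifts to $E$ with $0\mapsto e$. Since $E$ is Stein, $-\log\delta(\cdot,v)$ is plurisubharmonic, where we allow the constant $-\infty$. The same holds for $-\log$ of the Euclidean boundary distance ([J-P], Chapter 2).

The configuration space of a connected manifold of dimension at least two is connected. So for $h\in\mathcal D$ there is at most one continuous section
$$\sigma_h:\mathrm{Conf}(M_h)\to E$$
of $\pi$ which agrees with the inclusion $X\subset E$ on the real configurations outside some ball. It then does so outside every ball containing the support of $h$. Here we use that $\mathrm{Conf}(\mathbb R^d)\subset X$, which is the case $s=0$ of (ii).

We call $h$ *$\varepsilon$-good*, where $0<\varepsilon<1$, if $\sigma_h$ exists and
$$\delta(\sigma_h(z),v)\ge\varepsilon\qquad\text{whenever } z\in\mathrm{Conf}(M_h),\ \|v\|_z\le1.$$
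By lifting along rays, this says that $\pi$ has a section over $B(z,\varepsilon)$ through $\sigma_h(z)$. We call $h$ *good* if it is $\varepsilon$-good for some $\varepsilon$. For a linear map $A$ we have $\|(Az^1,\dots,Az^n)\|_z\le\|A\|$. Hence (i) implies that an $\varepsilon$-good map is $\varepsilon$-spacelike.

**Lemma 3.** *Let $h$ be $\varepsilon$-good and let $k\in\mathcal D$ have Lipschitz constant at most $\varepsilon/3$. Then $h+k$ is $\varepsilon/2$-good. If $z\in\mathrm{Conf}(M_h)$ and $\tilde z\in\mathrm{Conf}(M_{h+k})$ have the same real part, then*
$$B(\tilde z,\varepsilon/2)\subset B(z,\varepsilon),$$
*and $\sigma_{h+k}(\tilde z)$ is the value at $\tilde z$ of the section over $B(z,\varepsilon)$ through $\sigma_h(z)$.*

*Proof.* We have $\|\tilde z-z\|_z\le\varepsilon/3$ and $|\tilde z^{ab}|\le\frac43|z^{ab}|$. This gives the inclusion. The sections belonging to nearby points $z$ agree on the convex intersection of their domains. So the stated rule defines a continuous section over $\mathrm{Conf}(M_{h+k})$, and it has the required properties. $\square$

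Consequently, for a smooth family $(h_t)$ of good maps with compact parameter space, one $\varepsilon$ serves for all $t$, and $\sigma_{h_t}(z)$ is continuous in $(t,z)$.

**Lemma 4.** *There is a $\gamma=\gamma(\varepsilon,n)\in(0,1)$ with the following property. Let $f$ be a smooth disc in $V^n$ with $f^{ab}(\overline\Delta)\subset\Gamma_\varepsilon\setminus\{0\}$ for $a\ne b$, and let $\tau\in\Delta$. Then there is a disc $\psi$ in $\mathbb C\setminus\{0\}$ with $|\psi(\tau)|\ge\gamma$ and*
$$\|\psi(\zeta)v\|_{f(\zeta)}\le\|v\|_{f(\tau)}\qquad\text{for all }\zeta\in S,\ v\in V^n.$$

*Proof.* Put $m(\zeta):=\sum_{a<b}|f^{ab}(\tau)|/|f^{ab}(\zeta)|$ and let $\psi$ be a zero free disc with $|\psi|=1/m$ on $S$. The displayed inequality holds, and it remains to bound $-\log|\psi(\tau)|=\int\log m\,d\omega_\tau$ from above.

The disc $\ell_{ab}:=\log Q(f^{ab})-\log Q(f^{ab}(\tau))$ vanishes at $\tau$ and satisfies $|\mathrm{Im}\,\ell_{ab}|\le2\pi$. Therefore
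$$\int(\mathrm{Re}\,\ell_{ab})^2\,d\omega_\tau=\int(\mathrm{Im}\,\ell_{ab})^2\,d\omega_\tau\le4\pi^2.$$
By (1) we have $\log m\le\log(n^2/c)+\sum_{a<b}|\mathrm{Re}\,\ell_{ab}|$. This gives a bound depending only on $\varepsilon$ and $n$. $\square$

**Proposition 2.** *The filling of a smooth loop of $\varepsilon$-good maps consists of $\gamma\varepsilon$-good maps.*

*Proof.* For $p\in\mathrm{Conf}(\mathbb R^d)$ consider the disc
$$f_p(\zeta):=\bigl(\phi(\zeta,p^1),\dots,\phi(\zeta,p^n)\bigr).$$
Its boundary has the lift $\zeta\mapsto\sigma_{h_\zeta}(f_p(\zeta))$, which depends continuously on $p$. Let $P$ be the set of $p$ for which this lift extends to a lift $\tilde f_p:\overline\Delta\to E$ of $f_p$.

The set $P$ is open, and $\tilde f_p$ is continuous in $p$. By the maximum principle, the boundary distance of $E$ attains its minimum along $\tilde f_p$ on $S$. So if $p_j\to p$ with $p_j\in P$, the discs $\tilde f_{p_j}$ have boundary distance bounded from below, and $f_p$ lifts as well. Thus $P$ is closed. If all $p^a$ lie outside a large ball, then $f_p$ and the lift of its boundary are constant, so $p\in P$. Hence $P=\mathrm{Conf}(\mathbb R^d)$.

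For $\tau\in\Delta$ we can now define $\sigma_{h_\tau}(f_p(\tau)):=\tilde f_p(\tau)$. Let $\|v\|_{f_p(\tau)}\le1$ and take $\psi$ from Lemma 4. The function
$$\log|\psi|-\log\delta(\tilde f_p,v)$$
is upper semicontinuous on $\overline\Delta$, subharmonic on $\Delta$ and at most $-\log\varepsilon$ on $S$. Therefore $\delta(\tilde f_p(\tau),v)\ge\varepsilon|\psi(\tau)|\ge\gamma\varepsilon$. $\square$

Let $\mathcal G$ be the set of maps which can be joined to $0$ by a smooth path of good maps, and define
$$\Omega:=\bigcup_{h\in\mathcal G}\mathrm{Conf}(M_h)\subset V^n.$$
This set is connected. A map $h$ as in (ii) belongs to $\mathcal G$, and for it $\sigma_h$ is the inclusion into $X\subset E$. In particular $X\subset\Omega$. By Proposition 2 the filling of a loop in $\mathcal G$ lies in $\mathcal G$.

**Lemma 5.** *The set $\Omega$ is open, and the maps $\sigma_h$, $h\in\mathcal G$, are the restrictions of one holomorphic section $\sigma:\Omega\to E$ of $\pi$.*

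*Proof.* Suppose that $z$ lies on the graphs of $k_0,k_1\in\mathcal G$. Join them by a smooth path $(k_s)_{s\in[0,1]}$ of $\varepsilon$-good maps supported in a ball of radius $R\ge|z|$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and equal to $1$ on $[1,\infty)$. For $j\ge2$ fill the loop
$$h_\zeta:=k_{\chi(j\,\mathrm{Re}\,\zeta)}.$$

On $S$ the numbers $D_\zeta(z^a)$ are bounded independently of $j$. They vanish except on the two arcs $|\mathrm{Re}\,\zeta|\le1/j$. These arcs have harmonic measure $O(1/j)$, uniformly for $\tau$ in the real interval $(-1,1)$. Apply Lemma 2 to the constant discs $z^a$. It shows that the configurations $z_\tau\in\mathrm{Conf}(M_{h_\tau})$ with $\mathrm{Re}\,z_\tau=\mathrm{Re}\,z$ tend to $z$ as $j\to\infty$, uniformly for $\tau\in[-1,1]$.

By Proposition 2, $\tau\mapsto\sigma_{h_\tau}(z_\tau)$ is a path in $E$ from $\sigma_{k_0}(z)$ to $\sigma_{k_1}(z)$. For large $j$ its projection stays in a ball over which $\pi$ has a section through $\sigma_{k_0}(z)$. Uniqueness of path lifting gives $\sigma_{k_0}(z)=\sigma_{k_1}(z)$. So $\sigma$ is well defined.

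Now let $z\in\mathrm{Conf}(M_h)$ with $h\in\mathcal G$. Choose smooth functions $\chi_a$ with disjoint compact supports such that $\chi_a=1$ near $\mathrm{Re}\,z^a$. Every $\tilde z$ near $z$ lies on the graph of $h+k$, where
$$k:=\sum_a\chi_a\cdot\bigl(\mathrm{Im}\,\tilde z^a-h(\mathrm{Re}\,\tilde z^a)\bigr).\tag{3}$$
The Lipschitz constant of $k$ tends to zero as $\tilde z\to z$. By Lemma 3, applied to $sk$ for $s\in[0,1]$, we get $h+k\in\mathcal G$ and $\sigma(\tilde z)\to\sigma(z)$. Thus $\Omega$ is open and $\sigma$ is continuous, hence holomorphic. $\square$

The passage from discs to polynomial hulls rests on Poletsky's theorem.

**Fact 3** ([P]). Let $K$ be a compact subset of an open ball in $\mathbb C^m$, let $U$ be a neighbourhood of $K$ and let $z\in\widehat K$. For every $\eta>0$ there is a disc $g$ in that ball with $g(0)=z$ and $\omega_0(\{\zeta\in S;\ g(\zeta)\notin U\})<\eta$.

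**Lemma 6.** *Let $K\subset\Omega$ be compact and $z\in\widehat K$. Then $z\in\Omega$. If $K\subset X$, then $z$ is the centre of a disc with boundary in $X$.*

*Proof.* The polynomials $Q(z^{ab})$ map $K$ into the simply connected domain $\mathbb C\setminus(-\infty,0]$, and so they map $\widehat K$ into it. In particular the points $\mathrm{Re}\,z^a$ are distinct.

Cover $K$ by finitely many neighbourhoods of the kind constructed with (3), and let $U$ be their union. Let $\mathcal H\subset\mathcal G$ consist of the maps $h+sk$ used there, together with one path to $0$ from each of the finitely many maps $h$. There are $\varepsilon$ and $R$ such that all members of $\mathcal H$ are $\varepsilon$-good and supported in $\{|x|\le R\}$, and such that $K$ lies in the open ball of radius $R$. Any two members are joined by a smooth path in $\mathcal H$. Every point of $U$ lies on the graph of a member. If $K\subset X$, then (ii) and Lemma 3 allow us to arrange in addition that
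$$B(\tilde z,\varepsilon)\subset X\qquad\text{for all }h\in\mathcal H,\ \tilde z\in\mathrm{Conf}(M_h).\tag{4}$$

Given $\eta>0$, take $g$ as in Fact 3. Divide $S$ into finitely many arcs on each of which $g$ varies by less than $\eta$. If $g$ takes a value in $U$ on an arc, assign to the arc a member of $\mathcal H$ whose graph contains this configuration. Assign $0$ to the other arcs. Interpolating in $\mathcal H$ on intervals of total measure less than $\eta$ gives a smooth loop $(h_\zeta)$ with
$$\int_S D_\zeta(g^a(\zeta))\,d\omega_0(\zeta)\le C'\eta,\qquad a=1,\dots,n,$$
where $C'$ depends only on $\varepsilon$ and $R$.

Let $h_0\in\mathcal G$ be the centre of the filling. By Lemma 2,
$$\mathrm{Im}\,z^a-h_0(\mathrm{Re}\,z^a)\to0\qquad\text{as }\eta\to0.\tag{5}$$
By Proposition 2 the map $h_0$ is $\gamma\varepsilon$-good for every $\eta$. Form the correction (3) with $h=h_0$ and $\tilde z=z$, using cutoff functions which depend only on $z$. For small $\eta$ Lemma 3 applies to it, and we obtain $z\in\Omega$.

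Now assume (4). Let $f$ be the disc $f_p$ from the proof of Proposition 2 with $\mathrm{Re}\,f(0)=\mathrm{Re}\,z$, and put $v:=z-f(0)$. By (5) we have $\|v\|_{f(0)}<\gamma\varepsilon$ for small $\eta$. Take $\psi$ from Lemma 4 with $\tau=0$. The disc
$$f+\frac{\psi}{\psi(0)}\,v$$
has centre $z$, and its value at $\zeta\in S$ lies in $B(f(\zeta),\varepsilon)\subset X$. $\square$

*Proof of Theorem 2.* By Lemma 6 the domain $\Omega$ contains the polynomial hull of each of its compact subsets. So it is a domain of holomorphy, and it is Runge by the Oka–Weil theorem. A holomorphic function on $X$ extends to $E$, and composition with $\sigma$ extends it to $\Omega$. Hence $\Omega$ is the envelope of holomorphy of $X$.

The restriction $\mathcal O(\Omega)\to\mathcal O(X)$ is therefore an isomorphism of Fréchet spaces. For $z\in\Omega$ this gives a compact $K\subset X$ and a constant $C$ with $|F(z)|\le C\max_K|F|$ for all $F\in\mathcal O(\Omega)$. Applying this to the powers of a polynomial shows $z\in\widehat K$. Thus (a) implies (b). By Lemma 6, (b) implies (a). It also implies (c), since a disc is a uniform limit of polynomial maps with the same centre. Finally (c) implies (b) by the maximum principle. $\square$

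## 3. Geometry of the permuted tubes

Let $G_{\mathbb R}:=\mathrm{SO}_d(\mathbb R)$ be the group of Euclidean rotations, a compact real form of $G$. We apply Theorem 2 to the open set
$$X:=G_{\mathbb R}\cdot Y.$$
Note that $\mathcal U=G\cdot X$.

**Lemma 7.** *The set $X$ is connected and satisfies conditions* (i) *and* (ii) *of Theorem 2.*

*Proof.* Suppose that $w=x+iy\in T$ and that $Q(w)$ is real. Then $x_0y_0=-x'\cdot y'$, and so $|y_0|\le|x'|$. Hence
$$Q(w)=(x_0^2-|y'|^2)+(|x'|^2-y_0^2)>0.$$
This proves (i).

Condition (ii) is invariant under $G_{\mathbb R}$, so it suffices to consider $z=x+iy\in Y$. The times $x_0^a$ are distinct, and $|(y^{ab})'|<|x_0^{ab}|$. Therefore we can choose a smooth compactly supported $\beta:\mathbb R\to\mathbb R^d$ with $\beta(x_0^a)=y^a$ whose spatial part $(\beta_1,\dots,\beta_{d-1})$ has Lipschitz constant $\theta<1$. Let $l$ be a Lipschitz constant of $\beta_0$, and consider the closed cone
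$$\Lambda:=\{x+iy\in V;\ |y_0|\le l|x_0|,\ |y'|\le\theta|x_0|\}.$$

Let $m:=\binom n2$, and let $O\subset V^m$ be the set of tuples which some $g\in G_{\mathbb R}$ moves into $(T\cup-T)^m$. This set is open and is stable under positive scaling of each entry. It contains $(\Lambda\setminus\{0\})^m$. Indeed, the vectors of $\Lambda$ with $x_0\ne0$ lie in $T\cup-T$ and stay there under small rotations. Those with $x_0=0$ are real, and a generic small rotation moves finitely many nonzero real vectors into $T\cup-T$.

The set of unit vectors in $\Lambda$ is compact. So there is an $\varepsilon\in(0,1)$ such that
$$(w_1,\dots,w_m)\in O\quad\text{whenever}\quad|w_j-\lambda_j|\le3\varepsilon|\lambda_j|\ \text{ for some }\lambda_j\in\Lambda\setminus\{0\}.\tag{6}$$
Choose a smooth compactly supported $\chi:\mathbb R^{d-1}\to[0,1]$ which equals $1$ at the points $(x^a)'$ and satisfies $|\nabla\chi|\cdot\max|\beta|\le\varepsilon$. Set
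$$h(x):=\chi(x')\,\beta(x_0).$$
Then $z\in\mathrm{Conf}(M_h)$.

Let $s\in[0,1]$, and let $w$ be the difference of the points of $M_{sh}$ over $x\ne\tilde x$. The vector
$$\lambda:=x-\tilde x+is\chi(x')\bigl(\beta(x_0)-\beta(\tilde x_0)\bigr)$$
lies in $\Lambda\setminus\{0\}$, and $|w-\lambda|\le\varepsilon|x-\tilde x|\le\varepsilon|\lambda|$. Any vector within $\varepsilon|w|$ of $w$ is therefore within $3\varepsilon|\lambda|$ of $\lambda$. By (6) we get $B(\tilde z,\varepsilon)\subset X$ for all $\tilde z\in\mathrm{Conf}(M_{sh})$. This proves (ii).

Letting $s$ go to $0$ joins $z$ within $X$ to the connected set $\mathrm{Conf}(\mathbb R^d)$. So $X$ is connected. $\square$

Let $\Omega$ be the envelope of $X$ given by Theorem 2. By (b) it is stable under every affine automorphism of $V^n$ which preserves $X$. These include $\mathrm O_d(\mathbb R)$, the simultaneous translations by $V$ and the permutations of the points.

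**Lemma 8.** *The domain $\Omega$ is $G$-stable.*

*Proof.* Let $g_t\in G$, $t\in\mathbb C$, be the rotation by the angle $t$ in the $(w_0,w_1)$-plane. For real $t$ it lies in $G_{\mathbb R}$. For imaginary $t$ it is a Lorentz boost and preserves $T$. Thus $g_t\cdot Y\subset X$ for all $t\in\mathbb C$.

The open set $\{(z,t)\in\Omega\times\mathbb C;\ g_t\cdot z\in\Omega\}$ is pseudoconvex. Let $r(z)$ be the largest radius such that it contains $\{z\}\times\{|t|<r(z)\}$. Then $-\log r$ is plurisubharmonic on the connected set $\Omega$ and equals $-\infty$ on the open set $Y$. Hence $r\equiv\infty$, and every $g_t$ preserves $\Omega$. Together with $G_{\mathbb R}$ these elements generate $G$. $\square$

*Proof of Theorem 1.* The set $\mathcal U=G\cdot X$ is connected, and $X\subset\mathcal U\subset\Omega$ by Lemma 8. The restriction to $X$ of a holomorphic function on $\mathcal U$ extends to $\Omega$, and the extension agrees with the given function on $\mathcal U$. So $\Omega$ is also the envelope of $\mathcal U$. By Theorem 2, (a) implies (c). The maximum principle shows that (c) implies (b), and (b) implies (a) by Lemma 6. $\square$

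**Corollary 1.** *Every holomorphic function on $\mathcal U$ is a locally uniform limit of polynomials. If it is invariant under translations and $\mathrm O_d(\mathbb C)$, one can take polynomials in the squared distances $Q(z^a-z^b)$.*

*Proof.* The first statement is the Runge property. For the second, compose the approximating polynomials with the translation which moves the centre of mass to $0$, and average over $\mathrm O_d(\mathbb R)$. The first fundamental theorem for the orthogonal group then applies. $\square$

It remains to see that the functions which occur in field theory do not all extend further. Call a holomorphic function on a domain $W$ *tempered* if it is bounded by $Ce^{C\rho}$ for some $C$, where
$$\rho(z):=\log(1+|z|^2)+\max\{0,-\log\mathrm{dist}(z,\partial W)\}.$$

**Fact 4** ([Hö]). If $W$ is pseudoconvex and $P_1,\dots,P_k$ are tempered with $\sum|P_j|\ge C^{-1}e^{-C\rho}$, then $\sum P_jF_j=1$ for some tempered $F_j$.

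**Corollary 2.** *For every $z_*\in\partial\Omega$ there is a tempered holomorphic function on $\Omega$ which is invariant under translations, $\mathrm O_d(\mathbb C)$ and permutations, and which is unbounded near $z_*$.*

*Proof.* We work in the subspace $\sum z^a=0$ and extend functions by translation invariance. The reductive group $H:=\mathrm O_d(\mathbb C)\times S_n$ acts on this subspace and preserves $\Omega$. Let $P_1,\dots,P_k$ be generators of the algebra of invariant polynomials, normalised to vanish at $z_*$.

Suppose that they have a common zero $z\in\Omega$. Then the closures of $H\cdot z$ and $H\cdot z_*$ contain the same closed orbit. By the Hilbert–Mumford criterion there is an algebraic one-parameter subgroup $\lambda$ such that $\lim_{t\to0}\lambda(t)\cdot z$ lies in this orbit ([B]). The disc $t\mapsto\lambda(t)\cdot z$ has boundary in $\Omega$, so its centre lies in $\Omega$ by Lemma 6. Since $\Omega$ is open and $H$-stable, we get $z_*\in\Omega$, a contradiction.

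Thus the $P_j$ have no common zero in $\Omega$, and the global Łojasiewicz inequality for polynomials gives the lower bound required in Fact 4. Average the resulting $F_j$ over the compact group $\mathrm O_d(\mathbb R)\times S_n$, which preserves $\rho$. The averages are tempered and $H$-invariant, and they still satisfy $\sum P_jF_j=1$. Since all $P_j$ vanish at $z_*$, one of the $F_j$ is unbounded there. $\square$

*Remark.* Such a function has polynomial growth on each of the $n!$ tubes of $Y$. Its boundary values are therefore tempered, Poincaré invariant distributions which satisfy the spectrum condition ([S-W], Chapter 2). They are also local. Indeed, if one successive difference is a real spacelike Minkowski vector and the others lie in $T$, then a boost and a small rotation move the configuration into $Y$. The function is holomorphic at these points, so the boundary values of the two adjacent orderings agree there. Corollary 2 says nothing about the further consequences of positivity of the Hilbert space metric.

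*Example.* Let $d=2$, and suppose that $\mathrm{Re}\,Q(z^{ab})>0$ for all $a\ne b$. We use (c) to show that $z\in\Omega$. In the coordinates $\xi=w_0+iw_1$, $\eta=w_0-iw_1$ we have $Q=\xi\eta$ and $T=\{\mathrm{Re}\,\xi>0,\ \mathrm{Re}\,\eta>0\}$. Choose $t>0$ with $\mathrm{Re}(\xi^{ab}\eta^{ab})>t|\eta^{ab}|^2$ for all $a\ne b$, and put
$$f^a(\zeta):=\bigl(\xi^a+\zeta(\overline{\xi^a}-t\eta^a),\ \eta^a\bigr).$$
Write a point of $S$ as $\zeta=-\bar\lambda^2$ and apply the rotation $(\xi,\eta)\mapsto(\lambda\xi,\bar\lambda\eta)$. Every difference of the rotated configuration satisfies $\mathrm{Re}\,\xi=t\,\mathrm{Re}\,\eta$, and $\xi\eta>0$ if both real parts vanish. A further small rotation moves all differences into $T\cup-T$. Hence $f(S)\subset\mathcal U$.
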